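\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\homega}{\hat\omega}
\newcommand{\sm}{\smallsetminus}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Circle actions with four dimensional quotients]
{Classification of Hamiltonian circle actions with four dimensional
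quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify Hamiltonian circle actions on compact symplectic
six-manifolds whose reduced spaces have $b^+=1$, in terms of symplectic
curves in the reduced spaces. The weights and the fixed set are
arbitrary. The condition on $b^+$ is automatic unless the minimum and
the maximum are both four dimensional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that the circle acts effectively on a connected six dimensional
symplectic manifold $(M,\omega)$, with generating vector field $\xi$ and
moment map $H$, so that
$$\iota(\xi)\omega=-dH .$$
We call $(M,\omega,H)$ a \textbf{space} if $H$ is bounded below and is
proper as a map to some interval $(-\infty,T)$, where $T\le\infty$. An
\textbf{isomorphism} is an equivariant symplectomorphism that preserves
the moment maps.

At a regular value $t$, the \textbf{reduced space} $X_t=H^{-1}(t)/S^1$
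is a compact four dimensional orbifold with a symplectic form
$\omega_t$. When $t$ passes a critical value, its topology changes by
weighted blow-ups and blow-downs \cite{Gd}. So $b^+(X_t)$ does not
depend on $t$, and we call it the number $b^+$ of the space. Near an
extremum that is a point or a surface, the reduced spaces are weighted
projective planes or ruled surfaces. Hence a compact space has $b^+=1$
unless both of its extrema are four dimensional.

Examples with $b^+=1$ include the circle subgroups of the torus acting
on a six dimensional toric manifold or complexity one space. The Fano
threefolds $V_5$ and $V_{22}$ give examples whose symmetry does not
extend to a torus \cite{T,M2}. Further examples are obtained from a
sphere bundle over $\CP^2$ by blowing up any symplectic curve in a fixed
section.

Hamiltonian torus actions whose reduced spaces are points were
classified by Delzant \cite{De}. When the reduced spaces are surfaces,
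the classification is due to Karshon \cite{K} in dimension four, and to
Karshon and Tolman \cite{KT1,KT2} for tall spaces of any dimension. As
they point out in \cite{KT1}, the case of four dimensional reduced
spaces contains the classification of all symplectic four-manifolds. One
can still ask what the action adds to this four dimensional problem.

The published answers concern special classes of actions. H.~Li
\cite{Li} studied semifree actions on six-manifolds. Gonz\'alez
\cite{Gz} proposed to reconstruct a semifree action from its fixed point
data, under a \emph{rigidity} hypothesis which requires, among other
things, that the homologically trivial symplectomorphisms of each
reduced space form a connected group. Kessler and Wardenski
\cite{KW1,KW2} corrected and extended his theorem, and Cho \cite{Ch}
used this approach in the monotone semifree case. McDuff \cite{M2}
constructed the actions on $V_5$ and $V_{22}$ and proved their
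uniqueness by resolving the singularities of their reduced spaces.

In this paper we treat all spaces with $b^+=1$. We allow arbitrary
weights and fixed sets, and we make no rigidity hypothesis. Our
\emph{uniqueness} result, Theorem~\ref{unique}, says that a compact
space is determined by a neighborhood of its minimum, its critical
values, some discrete data, and the isotopy classes of certain
symplectic curves. Borrowing a word from \cite{KT1}, we call these
curves its \emph{painting}. Our \emph{existence} result,
Theorem~\ref{exist}, gives necessary and sufficient inequalities for
continuing a space past a critical value with prescribed data. When the
fixed points are isolated, Theorem~\ref{cone} shows that the critical
values can be moved freely, subject only to their order and to the
linear relations imposed by equivariant cohomology.

These results reduce the classification to the isotopy problem for
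symplectic curves in four-orbifolds. They do not solve that problem, and
Example~\ref{plane curves} shows that it cannot be avoided. When there
are no painted curves, the remaining invariants are cohomological; see
Corollary~\ref{torelli}. We prove nothing about spaces with $b^+>1$ or
about tori of higher rank.

The plan of building a space level by level is due to Gonz\'alez, and
the use of resolutions is due to McDuff. The four dimensional input,
Proposition~\ref{two families}, is a variant of the principle that
deformation implies isotopy \cite{M1,MO}.

\section{Statement and proof of the classification}
\label{sec:statement}

We begin with the data attached to a critical value. Write
$M^t=H^{-1}((-\infty,t])$. By an isomorphism from $M^t$ to $M'^t$ we
mean an isomorphism between neighborhoods of these sets.

A \textbf{branch curve} in a regular reduced space is a two dimensional
component of the fixed set of a nontrivial subgroup $\Z_k\subset S^1$. A
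\textbf{special point} is a point with nontrivial stabilizer that is
isolated in the fixed set of its stabilizer.

A fixed component $F$ that is not extremal has one of three types. Here
$a$, $b$ and $c$ are positive integers.
\begin{enumerate}
\item[I.] A point with weights $(-a,b,c)$.
\item[II.] A surface with normal weights $(-b,a)$.
\item[III.] A point with weights $(a,-b,-c)$.
\end{enumerate}
The local model for $F$ is $\C^3$, with coordinates $z_0,z_1,z_2$, or a
sum of two Hermitian line bundles over $F$, with the coupling form of
connections of constant curvature. Its \textbf{core} is the subbundle on
which the weights are negative.

Let $t$ be a regular value, and suppose that the next critical value
$\lambda$ is not the maximum. A \textbf{handle} for a fixed component
$F\subset H^{-1}(\lambda)$ is an isomorphism from a neighborhood of the
part of the core that lies over $[t,\lambda]$ onto a neighborhood of $F$
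in $M$. If $t$ is close to $\lambda$, the fixed components at level
$\lambda$ have disjoint handles. Their cores meet $X_t$ in the
\textbf{vanishing set} $V$. Its components are points, symplectic
curves, and symplectic orbifold spheres, for types I, II and III
respectively. We label each of them by the weights.

A fixed point of type III is \textbf{resonant} if $a=ib+jc$ for some
positive integers $i$ and $j$. A component of $V$ is \textbf{painted} if
it comes from a resonant point, or from a surface with $b=1$.

\begin{Definition}\label{matches}
An isomorphism $\varphi\colon M^t\to M'^t$ \textbf{matches} the
vanishing sets $V$ and $V'$ if there is a label preserving bijection
$V_j\mapsto V_j'$ between their components with the following
properties.
\begin{enumerate}
\item Some Hamiltonian isotopy of $X_t'$ carries $\varphi(V_j)$ to
$V_j'$ for all the painted components.
\item For each $k>1$, the map $\varphi$ carries the component of the
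fixed set of $\Z_k$ that meets $V_j$, if there is one, to the component
that meets $V_j'$.
\item If $V_j$ has type III, then $\varphi_*[V_j]=[V_j']$ in
$H_2(X_t';\Q)$.
\end{enumerate}
\end{Definition}

Here is the main theorem.

\begin{Theorem}[Uniqueness]\label{unique}
Let $M$ and $M'$ be compact spaces with $b^+=1$ and with the same
critical values. Let $t$ be a regular value in the image of $H$, let
$\lambda$ be the next critical value, and let
$\varphi\colon M^t\to M'^t$ be an isomorphism.
\begin{enumerate}
\item[(a)] For each $t'\in(t,\lambda)$, the map $\varphi$ extends to an
isomorphism $M^{t'}\to M'^{t'}$.
\item[(b)] Suppose that $\lambda$ is not the maximum and that $\varphi$
matches the vanishing sets. Then, after an equivariant Hamiltonian
isotopy, $\varphi$ extends to an isomorphism $M^{t'}\to M'^{t'}$ for
some $t'>\lambda$.
\item[(c)] If $\lambda$ is the maximum, then $M$ and $M'$ are
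isomorphic.
\end{enumerate}
\end{Theorem}

Conversely, an isomorphism of spaces carries handles to handles. So two
compact spaces with $b^+=1$ are isomorphic exactly when they have the
same critical values and some isomorphism near their minima can be
continued so that it matches the successive vanishing sets. Like the
attaching maps in a handle decomposition, each vanishing set is an
invariant only up to the automorphisms of the part below it.

\begin{proof}[Proof of Theorem \ref{unique}]
We use results from later sections. Part (a) is the first case of
Proposition~\ref{continue}. In part (b), Proposition~\ref{coincide}
allows us to assume that $\varphi(V)=V'$, and then the second case of
Proposition~\ref{continue} applies. Part (c) is Proposition~\ref{top}.
\end{proof}

\begin{Corollary}\label{torelli}
Let $M$ and $M'$ be compact spaces with $b^+=1$ and with the same
maximal value. Suppose that their non-extremal fixed components are
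isolated points, none of them resonant. Then $M$ and $M'$ are isomorphic
if and only if there are an isomorphism near the minima and a bijection
between the non-extremal fixed points which together preserve
\begin{enumerate}
\item the moment map values and the weights,
\item for each $k$, the partition of the non-maximal fixed components
by the components of $M^{\Z_k}$, and
\item the image of $H^2_{S^1}(M;\Q)$ in the equivariant cohomology of
the non-maximal fixed components.
\end{enumerate}
\end{Corollary}

\begin{proof}
Necessity is clear. For sufficiency, suppose inductively that
$\varphi\colon M^t\to M'^t$ induces the given identification of fixed
sets. By Theorem~\ref{unique}, it is enough to show that it matches the
next vanishing sets. There are no painted curves. A component of
$M^{\Z_k}$ that meets level $t$ has connected levels and contains a
fixed component below $t$. So (2) gives the second condition of
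Definition~\ref{matches}.

Let $\alpha$ and $\alpha'$ be classes that correspond under (3). The
equivariant cohomology of $M^t$ injects into that of its fixed set, so
$\varphi^*\alpha'=\alpha$ on $M^t$. The integral of $\alpha$ over the
vanishing sphere of a point $p$ is $\alpha|_p$ times a constant that
depends only on the weights. The classes $\alpha$ span $H^2(X_t;\Q)$
\cite{Ki}, so the third condition follows.
\end{proof}

We turn to existence. Let $t$ be a regular value of a space. A
\textbf{candidate} is a finite disjoint union $V\subset X_t$ of labeled
components of the following types.
\begin{enumerate}
\item[I.] A point whose stabilizer is $\Z_a$ and acts on the slice with
weights $b$ and $c$.
\item[II.] A closed connected symplectic curve, all of whose points have
stabilizer $\Z_b$, acting on the normal bundle with weight $a$.
\item[III.] A symplectic orbifold sphere whose preimage in $H^{-1}(t)$
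is $S^3$ with weights $(-b,-c)$, with normal bundle $S^3\times\C$ of
weight $a$.
\end{enumerate}
In Section~\ref{sec:cutting} we construct a resolution
$\rho\colon Y\to X_t$. It is a symplectic four-manifold in which the
preimage of $V$, of the branch curves and of the special points is a
normal crossing divisor $D=\bigcup D_i$. Let $\cE_D$ be the set of
classes $E$ of exceptional spheres in $Y$ such that $E\cdot D_i\ge0$ for
all $i$.

\begin{Definition}\label{positive}
A class $w\in H^2(X_t;\R)$ is \textbf{positive} if $w^2>0$ and
$w\cdot[\omega_t]>0$, if $\rho^*w\cdot E>0$ for all $E\in\cE_D$, and if
$w$ has positive integral on each branch curve and each curve in $V$,
except perhaps on the components of $V$ of type III.
\end{Definition}

By the Duistermaat-Heckman theorem, $[\omega_s]$ is an affine function
of $s$ near $t$. Let $w_s$ denote this affine function, for all
$s\in\R$.

\begin{Theorem}[Existence]\label{exist}
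Let $t$ be a regular value of a space with $b^+=1$, let $V\subset X_t$
be a candidate, and let $\lambda>t$. The following are equivalent.
\begin{enumerate}
\item $M^t$ extends to a space that continues beyond $\lambda$, has no
critical value in $[t,\lambda)$, and has vanishing set $V$ at level $t$.
\item The class $w_\lambda$ is positive and vanishes on the components
of $V$ of type~III.
\end{enumerate}
\end{Theorem}

By the local normal form theorem, one can close up a space when its last
level is that of a linear model for a maximum. In particular, one can do
so by a symplectic cut whenever the action on that level is free.

\begin{Example}\label{plane curves}
Start from a minimum $\CP^2$. Attach a fixed surface with weights
$(-1,1)$ along a symplectic curve $C\subset\CP^2$ of degree $d$, and
then cut. By Theorem~\ref{unique} and the connectedness of the
symplectomorphism group of $\CP^2$ \cite{Gr}, two such spaces with the
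same numerical data are isomorphic exactly when their curves are
symplectically isotopic. For $d\le17$ this always holds \cite{ST}.
\end{Example}

For the last theorem we regard the restriction of a class
$\alpha\in H^2_{S^1}(M;\R)$ to a fixed point $p$ as a number
$\alpha(p)$, normalized so that the class of $(\omega,H)$ has values
$H(p)$.

\begin{Theorem}\label{cone}
Let $M$ be a compact space with isolated fixed points, and let
$\alpha\in H^2_{S^1}(M;\R)$. Suppose that, for all fixed points $p$ and
$q$,
$$\alpha(p)<\alpha(q)\quad\text{if and only if}\quad H(p)<H(q).$$
Then $\alpha$ is represented by an invariant symplectic form with its
moment map.
\end{Theorem}

Note that we do not even assume that $\alpha$ has positive volume. We
prove Theorems \ref{exist} and \ref{cone} in Part~IV.

\section*{Part I: Four-manifolds}

\section{Positive currents}

In this section we give a criterion for a closed form to be cohomologous
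to a taming form. The method is Sullivan's duality \cite{Su}. See
\cite{Z} for related criteria of Nakai-Moishezon type.

Let $Y$ be a closed connected four-manifold with an almost complex
structure $J$ that is tamed by a symplectic form. Fix a Hermitian
metric. A $J$\textbf{-curve} is the image of a somewhere injective
$J$-holomorphic map from a closed connected Riemann surface. A
\textbf{positive current} is a functional on two-forms of the form
$$T(\beta)=\int\beta(v,Jv)\,dm(v),$$
where $m$ is a finite positive measure on the unit tangent bundle. For a
Borel set $A\subset Y$, restricting $m$ gives a positive current $1_AT$.
We say that $T$ is \textbf{closed} on an open set $U$ if $T(d\gamma)=0$
for all $\gamma$ with compact support in $U$.

The first lemma is a version of the Skoda-El Mir theorem; compare
\cite{E}.

\begin{Lemma}\label{extension}
Let $f\colon U\to\C$ be smooth, with $|\bar\partial_Jf|\lesssim|f|$, and
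let $Z=f^{-1}(0)$. If a positive current $T$ is closed on $U\sm Z$, then
$1_{U\sm Z}T$ is closed on $U$.
\end{Lemma}

\begin{proof}
The claim is local near $Z$, so we may assume that $u=-\log|f|>1$. Let
$\theta=d\arg f$. Let $p$ and $q$ be the values, on a unit vector $v$,
of the complex linear and antilinear parts of $df/f$. Then $q$ is
bounded, and
$$(\theta\wedge du)(v,Jv)=|p|^2-|q|^2 .$$
Let $\psi\ge0$ have compact support in $U$. Let $G$ be a smooth convex
function that vanishes near $0$ and has $0\le G'\le1$; then
$G(x)\le xG'(x)$. Since $T$ vanishes on $d(\psi^2G(1/u)\theta)$,
$$\int\psi^2\,G'(1/u)\,\frac{|p|^2}{u^2}\,dm\ \lesssim\
1+\int\psi\,G'(1/u)\,\frac{|p|}{u}\,dm .$$
By the Cauchy-Schwarz inequality, the left side is bounded independently
of $G$. Letting $G'$ increase to $1$, we see that $\psi|p|/u$ is square
integrable over $U\sm Z$.

Now let $\chi_N=\chi(u/N)$, where $\chi$ equals $1$ on $[0,1]$ and $0$
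on $[2,\infty)$. Then $|d\chi_N|\lesssim|du|/u$, and $d\chi_N$ is
supported where $N\le u\le2N$. By dominated convergence,
$T(\chi_Nd\gamma)=-T(d\chi_N\wedge\gamma)$ tends to zero for every
compactly supported $\gamma$.
\end{proof}

Near a smooth point, a $J$-curve is the zero set of such a function:
choose a defining function whose differential is complex linear along
the curve. Taking a product, we get the same near a crossing of two
smooth branches.

The next lemma is close to the positivity of intersections proved by
Cattalani \cite{C}. The quadratic estimate for angles in its proof also
appears in \cite{O}.

\begin{Lemma}\label{intersection}
Let $C$ be a $J$-curve and let $R$ be a closed positive current with
$1_CR=0$. Then $[R]\cdot[C]\ge0$.
\end{Lemma}

\begin{proof}
Choose vector fields $e_1,\dots,e_N$ that span $TY$, and let $f_y$ be
the time one flow of $\sum y_ie_i$. Average the currents
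$[f_{\varepsilon y}(C)]$ against a smooth compactly supported
probability density in $y$. For small $\varepsilon$ the result is a
smooth closed two-form $\beta_\varepsilon$, dual to $C$ and supported
within distance $O(\varepsilon)$ of $C$.

At a point $x$, the number $\beta_\varepsilon(v,Jv)$ is an integral of
$\tau\wedge v\wedge Jv$ over the unit tangent bivectors $\tau$ of those
surfaces that pass through $x$. The total weight of this integral is
$O(\varepsilon^{-4})$ times the area of $C$ in a ball of radius
$O(\varepsilon)$, and so it is $O(\varepsilon^{-2})$. Each $\tau$ is
within $O(\varepsilon)$ of a complex line. So the self-dual parts of
$\tau$ and of $v\wedge Jv$ make an angle $O(\varepsilon)$. The self-dual
and anti-self-dual parts of unit simple bivectors all have the same
length, and therefore $\tau\wedge v\wedge Jv\ge-O(\varepsilon^2)$.

It follows that $\beta_\varepsilon(v,Jv)$ is bounded below uniformly in
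$\varepsilon$. The mass of $R$ on the support of $\beta_\varepsilon$
tends to zero. Hence $[R]\cdot[C]=R(\beta_\varepsilon)\ge0$.
\end{proof}

\begin{Proposition}\label{taming}
Let $D$ be a union of embedded $J$-curves with normal crossings, and let
$\beta$ be a closed two-form that tames $J$ at the points of $D$.
Suppose that
$$[\beta]=[\omega]+\sum\kappa_i[C_i],$$
where $\omega$ tames $J$, the $\kappa_i$ are positive, and the $C_i$ are
finitely many $J$-curves with $[\beta]\cdot C_i>0$. Then
$\beta+d\gamma$ tames $J$ for some one-form $\gamma$ with compact
support in $Y\sm D$.
\end{Proposition}

\begin{proof}
If not, the Hahn-Banach theorem gives a nonzero positive current $T$
that is closed on $Y\sm D$ and has $T(\beta)\le0$. By
Lemma~\ref{extension}, $T_1=1_{Y\sm D}T$ is closed on $Y$. The current
$1_DT$ is either zero or positive on $\beta$. So it is enough to show
that $T_1(\beta)>0$ if $T_1\ne0$.

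Let $C=\bigcup C_i$. By Lemma~\ref{extension}, $1_CT_1$ is closed away
from the finitely many singular points of $C$. By the support and
constancy theorems \cite[4.1.15, 4.1.31]{F}, it equals $\sum a_i[C_i]$
there, with $a_i\ge0$. Moreover, $T_1$ has no mass at any single point.
To see this, apply it to $d(\chi_r\nu)$, where $\nu$ is a local
primitive of $\omega$ that vanishes at the point and $\chi_r$ is a
cut-off function at scale $r\to0$. Hence
$R=1_{Y\sm C}T_1=T_1-\sum a_i[C_i]$ is closed. By
Lemma~\ref{intersection},
$$T_1(\beta)=\sum a_i\,[\beta]\cdot C_i+R(\omega)
+\sum\kappa_i\,[C_i]\cdot[R]>0.\qedhere$$
\end{proof}

\section{Families of symplectic forms}

In this section we show that a path of symplectic forms is determined,
up to homotopy, by its initial point and its cohomology classes.

Let $(Y,\omega)$ be a closed connected symplectic four-manifold with
$b^+=1$. Let $D=\bigcup D_i$ be a \textbf{divisor}, that is, a union of
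embedded symplectic surfaces that cross orthogonally. Let $\cE$ be the
set of classes of exceptional spheres, and define $\cE_D\subset\cE$ as
in Section~\ref{sec:statement}. We use three facts.
\begin{enumerate}
\item[(F1)] The set $\cE$ is invariant under deformations of $\omega$.
Distinct elements of $\cE$ have non-negative intersection. For each
tamed $J$, each element of $\cE$ is a sum of classes of $J$-curves. See
\cite[Lemma 3.5]{LL} and \cite[\S2]{MO}.
\item[(F2)] Suppose that $A$ is integral, that $A^2>0$ and
$A\cdot[\omega]>0$, and that $A\cdot E\ge0$ for all $E\in\cE$. Then the
large multiples of $A$ have nonzero Gromov-Taubes invariant. So, for
each tamed $J$, they are sums of classes of $J$-curves. This rests on
the work of Taubes; see \cite[Theorem 2.9 and \S4]{LL} and \cite{M1}.
\item[(F3)] For each compact set of classes of positive square, only
finitely many integral classes of square $-1$ are orthogonal to one of
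its elements. This holds because the intersection form is Lorentzian.
\end{enumerate}

Let $\cP(Y,D)$ be the set of classes $w$ with $w^2>0$ and
$w\cdot[\omega]>0$ that are positive on all the $D_i$ and on $\cE_D$. It
is convex, and by (F3) it is open.

Call $J$ \textbf{regular} if it is tamed by a form deformation
equivalent to $\omega$, if $D$ is $J$-holomorphic, and if each $J$-curve
of negative square that is not contained in $D$ is an exceptional
sphere. A path of tamed structures for which $D$ is holomorphic can be
made regular by an arbitrarily small perturbation that vanishes along
$D$. Indeed, the usual transversality theory \cite{MS} applies to the
curves not contained in $D$. In a generic path, such a curve of genus
$g$ and class $A$ has index $2(c_1(A)+g-1)\ge-1$, and so its index is
non-negative. The adjunction formula then gives $A^2\ge g-1$, with
equality only for embedded curves.

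\begin{Lemma}\label{regular}
Let $J$ be regular. Let $\beta$ be a closed two-form that tames $J$
along $D$ and whose class lies in $\cP(Y,D)$. Then $\beta+d\gamma$ tames
$J$ for some $\gamma$ with compact support in $Y\sm D$.

If $J$ and $\beta$ vary in a smooth compact family, then $\gamma$ can be
chosen smoothly, and so that it extends a given smooth choice over a
closed set of parameters.
\end{Lemma}

\begin{proof}
The class $w=[\beta]$ is positive on every $J$-curve. For the components
of $D$ this is assumed. The other curves of negative square have classes
in $\cE_D$. The remaining curves have classes in the closure of the
component of the positive cone that contains $w$. By (F1), $w$ is
therefore positive on all of $\cE$.

Let $\omega'$ tame $J$. For small $\varepsilon>0$, choose a rational
class $A$ very close to $w-\varepsilon[\omega']$. Then $w-A$ contains a
taming form. By (F3) and (F2), $A$ is a positive combination of
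$J$-curves. Now apply Proposition~\ref{taming}.

The condition on $\gamma$ is open and convex, so the last claim follows
by a partition of unity.
\end{proof}

\begin{Proposition}\label{two families}
Let $\omega_t$, for $0\le t\le1$, be symplectic forms with
$\omega_0=\omega$. Suppose that near $D$ they all tame one almost
complex structure $J_D$ for which $D$ is holomorphic. Let $\Gamma$ be
the set of smooth families of one-forms $\gamma_t$, vanishing near $D$
and for $t$ near $0$, such that each $\omega_t+d\gamma_t$ is symplectic.
Then $\Gamma$ is smoothly path connected.
\end{Proposition}

\begin{proof}
Let $\gamma'\in\Gamma$. Choose a path $J_\sigma$, for $-1\le\sigma\le1$,
that equals $J_D$ along $D$, such that $J_t$ is tamed by $\omega_t$ and
$J_{-t}$ is tamed by $\omega_t+d\gamma'_t$ for $t\ge0$. Perturb it to be
regular.

Every class $[\omega_t]$ lies in $\cP(Y,D)$, and every $\omega_t$ tames
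every $J_\sigma$ along $D$. By Lemma~\ref{regular}, there is a smooth
family $\gamma(\sigma,t)$, vanishing near $D$, such that
$\omega_t+d\gamma(\sigma,t)$ tames $J_\sigma$. We may prescribe that
$\gamma(t,t)=0$, that $\gamma(-t,t)=\gamma'_t$, and that $\gamma=0$ near
$(0,0)$. Then the families $\gamma(st,t)$, for $-1\le s\le1$, form a
path in $\Gamma$ from $\gamma'$ to $0$.
\end{proof}

Observe that the homotopy has two parameters, but its construction uses
only a path of almost complex structures. This is why no rigidity
hypothesis is needed. We also record a case of
\cite[Theorem 1.2.7]{MO}.

\begin{Lemma}\label{sphere}
If $J$ is regular, each $E\in\cE_D$ is represented by a unique embedded
$J$-holomorphic sphere.
\end{Lemma}

\begin{proof}
Write $E$ as a sum of $J$-curves. One of them, $B$, has $E\cdot B<0$. It
is not contained in $D$, and it has negative square by positivity of
intersections. So $B$ is an exceptional sphere, and (F1) gives $[B]=E$.
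Uniqueness follows from $E^2<0$.
\end{proof}

\section*{Part II: Continuing an isomorphism}

\section{Cutting}\label{sec:cutting}

In this section we replace the reduced spaces over an interval by a
single smooth four-manifold.

Let $I=[t_0,t_1]$. We assume either that $I$ consists of regular values,
or that $t_1$ is its only critical value, that $t_1$ is not the maximum,
and that handles have been chosen from level $t_0$. Let $W$ be the union
of the cores over $I$; it is empty in the first case. Let $S$ be the
union of $W$ and the set of points in $H^{-1}(I)$ with nontrivial
stabilizer. Let $w_t$ be the affine function that gives the reduced
classes near $t_0$. Here we only require that $\omega$ be a closed
invariant form with moment map $H$ that is nondegenerate near $S$.

\begin{Lemma}\label{cut}
There exist an arbitrarily thin closed invariant neighborhood $K$ of
$S$, a number $\eta>0$, a closed four-manifold $Y$ containing a normal
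crossing union of surfaces $D$, and a level preserving diffeomorphism
$$\bigl(H^{-1}[t_0,t_1+\eta]\sm K\bigr)/S^1\ \cong\
(Y\sm D)\times[t_0,t_1+\eta],$$
with the following properties.
\begin{enumerate}
\item The reduced forms extend to a smooth family of closed forms
$\homega_t$ on $Y$. Near $D$ these are symplectic and make $D$ a
divisor, and they all tame one almost complex structure for which $D$ is
holomorphic.
\item There is a map $\rho\colon Y\to X_{t_0}$ that collapses negative
definite chains of spheres in $D$ and is a homeomorphism elsewhere.
Moreover,
$$[\homega_t]=\rho^*w_t-\sum\delta_i[D_i],$$
where the $\delta_i$ are arbitrarily small positive constants.
\end{enumerate}
\end{Lemma}

\begin{proof}
The set $S$ consists of four dimensional \emph{walls} and two
dimensional \emph{lines}. The walls are swept out by the branch curves
and the curves of the vanishing set. The lines are swept out by the
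special points and the points of the vanishing set. Near a line, and
near a core of type III, the normal form gives an action of a
three-torus $T$ that contains our circle, and the adjacent walls are
coordinate hyperplanes. By the equivariant symplectic neighborhood
theorem, each wall $N$ has a neighborhood with a Hamiltonian circle
action that rotates its normal discs and agrees with the actions already
given. Let $\mu_N\ge0$ be its moment map.

Remove the sets $\{\mu_N<\varepsilon_N\}$. Near a line, the reduced
space is toric for the group $T/S^1$. Its moment image is a wedge, which
is independent of $t$ if we use the two normal moment maps as
coordinates. Remove the tip of what is left of this wedge, along a fixed
convex polygonal path with at least one edge, chosen so that all the new
vertices satisfy Delzant's condition. We call this a
\textbf{truncation}. For a core $N$ of type III, take $\varepsilon_N$
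much larger than the sizes of the adjacent cuts. Then the edge
$\mu_N=\varepsilon_N$ has positive length up to and slightly beyond
level $t_1$. Let $K$ be the closure of the removed set. If $\eta$ is
small, the action is free off $K$ over $[t_0,t_1+\eta]$, and the
combinatorial type of the cut is constant.

In each reduced space, collapse the boundary that we have created along
the orbits of the corresponding circles \cite{Le}. The result is smooth:
along a wall because the stabilizer only rotates the normal disc, and
near a line by Delzant's condition. We obtain a bundle over
$[t_0,t_1+\eta]$ with fibers $(Y,D)$ and closed forms $\homega_t$.
Trivialize it by a vector field that is tangent to $D$ and is invariant
under the local torus actions near $D$. Its flow preserves the
splittings of $TY$ along $D$ into tangent and normal planes. These
planes are orthogonal and positively oriented for every $\homega_t$. Any
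almost complex structure that preserves them, with their orientations,
is as required in (1).

Shrinking the cuts to zero gives the map $\rho$, which collapses the
chains created by the truncations. The formula in (2) is the usual one
for the class of a cut. It holds for all $t$ because both sides are
affine.
\end{proof}

In particular, $b^+(Y)=b^+(X_{t_0})$. We call $(Y,D)$ a
\textbf{resolution}. The same construction applies to a single reduced
space, to any part of the vanishing set, and to paths of forms.

\section{Continuation}

In this section we prove the main step of Theorem~\ref{unique}.

A form on $M$ is \textbf{basic} if it is invariant and is annihilated by
$\xi$. If $\gamma$ is a basic one-form, then $\omega+d\gamma$ again has
moment map $H$, and away from the fixed set it is nondegenerate exactly
where its reduced forms are. For a path of such symplectic forms,
Moser's vector field is invariant and preserves $H$. Also, a Hamiltonian
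isotopy of $X_t$ is induced by an equivariant Hamiltonian isotopy of $M$
that is supported near level $t$.

\begin{Lemma}\label{germs}
Let $Q$ be the preimage, in a regular level, of a point or of a closed
connected symplectic curve. Let $f_0$ and $f_1$ be isomorphisms from a
neighborhood of $Q$ to open subsets of $M'$, with $f_0(Q)=f_1(Q)$.
Suppose that one of the following holds.
\begin{enumerate}
\item The maps $f_0$ and $f_1$ agree on $Q$ and on its symplectic normal
bundle.
\item $Q$ is an orbit, or a three-sphere with a linear action.
\end{enumerate}
Then an equivariant Hamiltonian isotopy, supported near $f_0(Q)$,
carries $f_0$ to $f_1$ near $Q$.
\end{Lemma}

\begin{proof}
In the first case, the uniqueness of neighborhoods of submanifolds of
constant rank \cite{Ma} gives an isotopy of germs that fixes $Q$. It is
Hamiltonian because it fixes $Q$, and so it can be cut off.

In the second case, the group of automorphisms of $Q$ with its two-form
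and its normal bundle is connected. For an orbit, this is because the
centralizer of a finite cyclic subgroup of $\operatorname{Sp}(4,\R)$ is
connected. For a three-sphere, it is because the symplectomorphism group
of $Q/S^1$ is connected, by the theorems of Smale and Moser, and so is
the space of maps from $Q/S^1$ to the circle. Since $H^1(Q/S^1;\R)=0$, a
path in this group is induced by an equivariant Hamiltonian isotopy.
This reduces us to the first case.
\end{proof}

\begin{Proposition}\label{continue}
Let $M$ and $M'$ be spaces with $b^+=1$, and let
$\varphi\colon M^{t_0}\to M'^{t_0}$ be an isomorphism. Suppose that one
of the following holds for both spaces.
\begin{enumerate}
\item The interval $[t_0,t_1]$ consists of regular values.
\item Its only critical value is $t_1$, which is not the maximum, and
$\varphi$ carries the labeled vanishing set of $M$ to that of $M'$.
\end{enumerate}
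Then $\varphi$ extends to an isomorphism from $M^{t_1}$ to $M'^{t_1}$;
in the second case, after an equivariant Hamiltonian isotopy.
\end{Proposition}

\begin{proof}
\emph{Step 1: the handles.} For types I and III, corresponding handles
have the same model. By Lemma~\ref{germs}, we may assume that $\varphi$
agrees with the identity map of this model near the boundary $Q$ of the
core.

For type II, the core is a disc bundle with boundary $Q$. Extend
$\varphi|_Q$ radially to a level preserving diffeomorphism of the cores.
The two symplectic forms on the core then have the same moment map and
the same class, and their reduced spaces are surfaces. So the segment
between them consists of symplectic forms, and Moser's method corrects
the extension, relative to $Q$, to an isomorphism. The normal bundles of
the cores have the same weight along the fixed surfaces, so their given
isomorphism over $Q$ extends as well. The neighborhood theorem now gives
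an isomorphism of handles, and Lemma~\ref{germs} makes $\varphi$ agree
with it near $Q$.

Thus we may assume that $\varphi$ is defined near $M^{t_0}\cup W$.

\emph{Step 2: a smooth extension.} Choose invariant gradient-like vector
fields on $M$ and $M'$ that correspond under $\varphi$ and whose
descending manifolds are the cores. Choose them so that, along the lines
that are not in $W$, their flows preserve the symplectic structure of
the normal bundles. Conjugating the two flows extends $\varphi$ to a
level preserving equivariant diffeomorphism from $M^{t_1+\eta}$ to
$M'^{t_1+\eta}$, for small $\eta$.

So we now have two forms $\omega$ and $\omega'$ on one manifold. They
have the same moment map, they agree near $M^{t_0}\cup W$, and their
reduced forms agree at the special points. Integrating along the flow,
we get $\omega'-\omega=d\gamma$, where $\gamma$ is basic and vanishes
near $M^{t_0}\cup W$.

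\emph{Step 3: the points with nontrivial stabilizer.} At a point of a
branch curve that is not special, the stabilizer forces the tangent and
normal planes to be orthogonal for both reduced forms. By continuity,
the two forms orient each plane in the same way. Hence all the forms
$\omega+s\,d\gamma$, for $0\le s\le1$, are nondegenerate along $S$.
Moser's vector field is invariant, preserves $H$, and vanishes near $W$.
So its flow preserves $S$ and is defined near $S$. After cutting it off
and composing, we may assume that $\omega=\omega'$ near
$M^{t_0}\cup S$.

\emph{Step 4: the remaining points.} Apply Lemma~\ref{cut}, with $K$
inside the region where the forms agree. On
$(Y\sm D)\times[t_0,t_1+\eta]$, the closed form $\omega'-\omega$
vanishes near $D$ and near level $t_0$. By integration in $t$, it is the
differential of a family of one-forms $\gamma'_t$ on $Y$ that also
vanishes there. The forms $\homega_t+d\gamma'_t$ are symplectic.

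By Proposition~\ref{two families}, $\gamma'$ is joined to $0$ by a path
of such families. Pull these back to $M$ and extend them by zero. We
obtain basic one-forms $\gamma^s$ such that $\omega+d\gamma^s$ is a path
of symplectic forms from $\omega$ to $\omega'$. Moser's flow is the
identity near $M^{t_0}$, and it gives the required isomorphism.
\end{proof}

\section*{Part III: Reducing to the painting}

\section{Exceptional spheres}

In this section we show that the unpainted components of a vanishing set
are determined by discrete data.

Suppose that a symplectic surface meets a divisor transversally and
positively at a smooth point. Then it can be deformed near that point,
through such surfaces, until it coincides with a given normal disc. This
can be done in families; compare \cite[Lemma 2.3]{Gm} and
\cite[\S3]{MO}. We call this \textbf{straightening}.

\begin{Lemma}\label{isotopy}
Let $X$ be a regular reduced space with $b^+=1$, and let $(Y,D)$ be a
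resolution. Let $E$ and $E'$ be rationally homologous symplectic
orbifold spheres in $X$, along which we have not cut. Suppose that they
meet the removed set only in the following ways:
\begin{enumerate}
\item at a truncated point, where both coincide with the same coordinate
axis;
\item at a branch curve, which each of them meets once, in a normal
disc.
\end{enumerate}
If they give exceptional spheres in $Y$, then a Hamiltonian isotopy of
$X$ carries $E$ to $E'$. It can be supported away from those points and
curves, among the ones that we cut, that $E$ does not meet.
\end{Lemma}

\begin{proof}
The two exceptional spheres have the same intersection numbers with the
collapsed curves and the same image in $H_2(X;\Q)$. So their
intersection number is $-1$, and by (F1) they have the same class. This
class lies in $\cE_D$.

Choose tamed structures $J_0$ and $J_1$ for which $D\cup E$ and
$D\cup E'$, respectively, are holomorphic. Join them by a path for which
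$D$ is holomorphic, and perturb it to be regular. By Lemma~\ref{sphere}
and automatic transversality, we get a path of symplectic spheres $E_s$
from $E$ to $E'$. Each of them meets each component of $D$ at most once,
transversally and positively. After a small perturbation they avoid the
crossing points of $D$.

Let $x_s$ be the intersection of $E_s$ with a component $D_i$. If $D_i$
comes from a branch curve, straighten $E_s$ at $x_s$. Otherwise, $D_i$
is the sphere at the end of a chain, and it contains at most one
crossing point. So the loop $x_s$ is contractible in the complement of
the crossing points. After composing with a loop of Hamiltonian
diffeomorphisms that preserve $D$, we may assume that $x_s$ is constant.
After straightening, $E_s$ coincides with $E$ near this point.

The spheres $E_s$ now extend across the removed set to a smooth family
of symplectic suborbifolds of $X$. Such a family is generated by a
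Hamiltonian that is supported nearby: take a function that vanishes on
$E_s$ and whose differential is dual to the normal velocity.
\end{proof}

\begin{Proposition}\label{coincide}
Let $M$ and $M'$ have $b^+=1$. If $\varphi\colon M^t\to M'^t$ matches
the vanishing sets, then, after a Hamiltonian isotopy,
$\varphi(V_j)=V_j'$ for all $j$.
\end{Proposition}

\begin{proof}
Identify the two reduced spaces by $\varphi$. We move the components
into place one after another, by isotopies that preserve those already
in place. The painted curves are handled by hypothesis. Those of type II
with $b>1$, and those of type III with $\gcd(b,c)>1$, are branch curves,
and they are in place by Definition~\ref{matches}(2). By the same
condition, a point of type I is either a special point that is already
in place, or lies in the same connected orbit type stratum as its
target. In the latter case we move it within this stratum.

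Now let $E$ be a component of type III that is not resonant and has
$\gcd(b,c)=1$, and let $E'$ be its target. Only the two poles of $E$ can
have nontrivial stabilizer. If a pole is special, then it is also a pole
of $E'$, and by Lemma~\ref{germs} we may assume that the two handles
agree near it. If it is a non-special point of a branch curve, we
straighten $E$ and $E'$ where they meet that curve. Form a resolution by
cutting along the branch curves and the components already in place. At
the special poles of $E$, use the minimal truncation in the coordinates
of the handle. By Lemma~\ref{isotopy}, it remains to show that $E$ and
$E'$ have square $-1$ in $Y$.

Let $v_0,v_1,v_2$ be the images of the standard basis in
$\Z^3/\Z(a,-b,-c)$, so that
$$av_0=bv_1+cv_2 .$$
The vector $v_0$ is primitive. Choose a basis in which $v_0=(0,1)$ and
in which $v_1$ and $v_2$ are positive multiples of $(1,x)$ and $(-1,y)$.
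Then $x+y>0$. In the fan of the minimal resolution, the neighbors of
$v_0$ are $(1,\lceil x\rceil)$ and $(-1,\lceil y\rceil)$. So $E$ and
$E'$ have square $-m$, where $m=\lceil x\rceil+\lceil y\rceil\ge1$.

If $m\ge2$, then the integral linear form $\chi=(1-\lceil x\rceil,1)$
equals $1$ on $v_0$ and is positive on $v_1$ and $v_2$. This gives a
resonance $a=b\chi(v_1)+c\chi(v_2)$. Therefore $m=1$.
\end{proof}

\section{The maximum}

In this section we show that the maximum contributes no invariant other
than its value.

\begin{Proposition}\label{top}
Let $M$ and $M'$ be compact spaces with $b^+=1$ and with the same
maximal value $\lambda$. Suppose that neither has a critical value in
$[t_0,\lambda)$, and that there is an isomorphism
$\varphi\colon M^{t_0}\to M'^{t_0}$. Then $M$ and $M'$ are isomorphic.
\end{Proposition}

\begin{proof}
By Proposition~\ref{continue}, we may take $t_0$ as close to $\lambda$
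as we like. The reduced volumes of the two spaces agree on
$[t_0,\lambda)$. They vanish at $\lambda$ to order $0$, $1$ or $2$,
according to whether the maximum has dimension $4$, $2$ or $0$. So the
two maxima have the same dimension.

\smallskip\noindent\emph{A four dimensional maximum.}
Each space is the symplectic cut at $\lambda$ of a space for which
$[t_0,\lambda]$ consists of regular values. Apply
Proposition~\ref{continue} to these spaces, and then cut.

\smallskip\noindent\emph{An isolated maximum.}
The level $P=H^{-1}(t_0)$ is a five-sphere with a linear action. Its
weights $(-a,-b,-c)$ are determined by the dimensions of the fixed sets
of the finite subgroups. So the two spaces have the same model near the
maximum, and $\varphi$ becomes an automorphism $g$ of a neighborhood of
$P$ in this model. It is enough to deform $g$ to the identity near $P$
by an equivariant Hamiltonian isotopy.

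Let $L=\{z_0=0\}\subset P/S^1$. We first arrange that $g(L)=L$. If two
weights have a common factor, we name them $b$ and $c$, and then this is
automatic. Suppose that the weights are pairwise coprime. Each pole of
$L$ is either fixed by $g$ or has trivial stabilizer. So, by
Lemma~\ref{germs}, we may assume that $g$ is the identity near both
poles. Define $v_j$, $x$ and $y$ as in the proof of
Proposition~\ref{coincide}. Now $av_0+bv_1+cv_2=0$, so $x+y<0$, and
there is an integer $n$ with $x<n<1-y$. Truncate at the poles so that
the neighbors of $v_0$ are $(1,n)$ and $(-1,1-n)$. Then $L$ and $g(L)$
give exceptional spheres, and Lemma~\ref{isotopy} applies.

By Lemma~\ref{germs}, we may now assume that $g$ is the identity near
the preimage of $L$. The complement of this preimage in $P$ is
$S^1\times_{\Z_a}B$, where $B\subset\C^2$ is an open ellipsoid. So $g$
induces a compactly supported $\Z_a$-equivariant symplectomorphism of
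$B$. The group of these is contractible, by the equivariant version of
Gromov's theorem \cite{Gr}, \cite[Theorem 3.29]{CP}. After a Hamiltonian
isotopy, therefore, $g$ rotates each orbit in $P$ by an angle that is
given by a smooth invariant function $f$. The flow of $(t_0-H)f$ undoes
this. Now $g$ is the identity on $P$. By the uniqueness of coisotropic
neighborhoods, it is isotopic to the identity near $P$.

\smallskip\noindent\emph{A two dimensional maximum.}
By the normal form, the reduced spaces of $M$ over $[t_0,\lambda)$ are
all one orbifold $X$, with a fibration $\pi$ over the maximum
$(F,\sigma)$, and
$$\omega_t=\pi^*\sigma+(\lambda-t)\beta ,$$
where $\beta$ is closed and positive on the fibers. The branch curves
are at most two sections. Using $\varphi$ at level $t_0$, we get a
second fibration $\pi'$ of $X$ from $M'$, and
$[\pi^*\sigma]=[\pi'^*\sigma']$.

We claim that $\pi$ and $\pi'$ are joined by a path of fibrations with
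$\omega_{t_0}$-symplectic fibers. Straighten the fibers of $\pi'$ at the
branch curves, and cut along these curves. We get a ruled surface $Y$
with two rulings whose fibers are homologous. Since $t_0$ is close to
$\lambda$, the fibers are small compared with the base. So, for every
tamed $J$, the $J$-holomorphic spheres in this class are the fibers of a
ruling, which depends smoothly on $J$ \cite{LM}. Take a path of tamed
structures for which $D$ is holomorphic and whose ends give our two
rulings. Straighten the resulting rulings along $D$ and extend them to
$X$. This proves the claim.

This path of fibrations is induced by an equivariant isotopy of the
level set. It deforms $\varphi$ on that level to an equivariant map of
three-sphere bundles. By Smale's theorem, the orientation preserving
equivariant diffeomorphisms of a fiber retract to the unitary ones. So
we can deform further, through bundle maps, to a unitary bundle map that
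covers a symplectomorphism $F\to F'$. Throughout, the pullback of
$\omega'_{t_0}$ is positive on the fibers of $\pi$.

Carry out this deformation as $t$ increases from $t_0$. This extends
$\varphi$ to a level preserving equivariant diffeomorphism from $M$ to
$M'$. The pullback $\omega''$ of $\omega'$ has reduced forms
$\pi^*\sigma+(\lambda-t)\beta_t$. Here the $\beta_t$ are cohomologous to
$\beta$ and positive on the fibers. They equal $\beta$ near $t_0$, and
they are constant near $\lambda$.

If $t_0\le\tau\le t$, then $\pi^*\sigma+(\lambda-t)\beta_\tau$ is a
convex combination of $\pi^*\sigma$ and a symplectic form that is
positive on the fibers, and so it is symplectic. We may therefore deform
$\beta_t$ to $\beta_{\tau(t)}$, where $\tau(t)=t_0$ until $t$ is very
close to $\lambda$, and $\tau(t)=t$ near $\lambda$. After this, the
linear homotopy to $\omega_t$ is symplectic, because $\lambda-t$ is very
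small wherever the two forms differ.

We have joined the reduced forms of $\omega''$ to those of $\omega$
through cohomologous families. The homotopy is constant near $t_0$. Near
$F$ it is induced by the segment between $\omega''$ and $\omega$, which
consists of symplectic forms there. Choose primitives smoothly, and
patch them near $F$ with multiples of a basic primitive of
$\omega''-\omega$. This lifts the homotopy to a path of symplectic forms
$\omega+d\gamma^s$ on $M$, with $\gamma^s$ basic. Its ends have the same
reduced forms as $\omega$ and $\omega''$, so they are joined to these by
segments of symplectic forms. Moser's theorem completes the proof.
\end{proof}

\section*{Part IV: Existence}

\section{Attaching handles}

In this section we prove Theorem~\ref{exist}. We write $t_0$ for the
regular value in its statement, and we use the notation of
Section~\ref{sec:cutting} with $t_1=\lambda$.

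\begin{Lemma}\label{along S}
Let $\omega$ be a closed invariant form with moment map $H$ that is
symplectic near $M^{t_0}\cup W$. Suppose that its reduced classes are
positive on the branch curves that are not contained in $W$. Then
$\omega+d\gamma$ is nondegenerate along $S$ for some basic $\gamma$ that
vanishes near $M^{t_0}\cup W$.
\end{Lemma}

\begin{proof}
We modify the reduced forms by exact forms, smoothly in $t$. Near a
special point all closed forms are exact, so we can prescribe any
symplectic germ there. The integral over a branch curve is positive, so
we can next make the restriction to the curve positive, without changing
it near the special points or near $W$. Finally, add a large multiple of
$d(\psi r^2\vartheta)$. Here $r$ is the radius and $\vartheta$ is a
connection form on the normal bundle of the curve, and $\psi$ is a
cut-off function. This makes the form positive on the normal planes. The
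stabilizer forces these to be orthogonal to the tangent planes, so the
form is now nondegenerate along the curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Suppose that the extension exists. The reduced volume is positive on
$[t_0,\lambda]$, so $w_\lambda^2>0$ and $w_\lambda\cdot w_{t_0}>0$. The
reduced area of a wall tends to zero at $\lambda$ exactly when the wall
is a core of type III. For $E\in\cE_D$, Lemma~\ref{cut} gives
\begin{equation}\label{on E}
\rho^*w_t\cdot E=[\homega_t]\cdot E+\sum\delta_i\,D_i\cdot E>0
\end{equation}
for all $t\in[t_0,\lambda]$. So (2) holds.

Conversely, assume (2). For each component of $V$, take the local model
with the given weights and with critical value $\lambda$. For type II,
its two line bundles are determined by the level set over the curve and
by the normal bundle, and its fixed surface has area determined by
$w_\lambda$. For type III, the vanishing of $w_\lambda$ says that the
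sphere has the same area as in the model. In each case, by the
neighborhood theorem, the model near the boundary of its core is
isomorphic to the given space near the component.

Attach these handles, and extend by a product elsewhere. We get a
manifold with a circle action and a proper invariant function $H$,
defined slightly beyond $\lambda$, which retracts equivariantly onto
$M^{t_0}\cup W$. So the equivariant class of $(\omega,H)$ extends to the
whole manifold. Represent it by a closed invariant form with a moment
map $H'$, agreeing with $(\omega,H)$ near $M^{t_0}\cup W$. Adding the
differential of $H-H'$ times a connection form changes the moment map to
$H$. By Lemma~\ref{along S}, we can make the form nondegenerate near
$S$. Now apply Lemma~\ref{cut}.

We claim that $[\homega_t]\in\cP(Y,D)$ for all
$t\in[t_0,\lambda+\eta]$, if the cut is thin and $\eta$ is small. The
class $\rho^*w_t$ lies in the positive cone and is positive on $\cE_D$.
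This holds for $t=t_0$ by \eqref{on E}, for $t=\lambda$ by hypothesis,
and in between by convexity. By (F3), it remains true after a small
perturbation. Finally, $[\homega_t]\cdot D_i>0$, because $\homega_t$ is
symplectic on $D_i$. This proves the claim.

Choose a regular $J$ that is tamed by $\homega_{t_0}$, and along $D$ by
all the $\homega_t$. By Lemma~\ref{regular}, there are one-forms
$\gamma_t$, vanishing near $D$ and for $t$ near $t_0$, such that each
$\homega_t+d\gamma_t$ tames $J$. Add the differential of the
corresponding basic form. The result is symplectic, and it has the given
handles.
\end{proof}

\section{Moving the critical values}

In this section we prove Theorem~\ref{cone}. For a regular reduced space
$X$, let $\cK(X)$ be the set of classes of symplectic forms that are
deformation equivalent to the reduced form.

\begin{Lemma}\label{K}
Let $V\subset X$ be a vanishing set, possibly empty. A class that has
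positive integral on all the curves of $V$ lies in $\cK(X)$ if and only
if it is positive. In particular, $\cK(X)$ is convex.
\end{Lemma}

\begin{proof}
Let $w\in\cK(X)$. Branch curves are symplectic for every symplectic form
on $X$. Make the truncations, and the cuts along the branch curves, for
all the forms in a deformation. The remaining cuts do not change the
deformation type of $Y$. As in \eqref{on E}, we find that $w$ is
positive.

Conversely, let $w$ be positive. Represent it by a closed form that
equals the reduced form near the truncated points, and that near each
curve to be cut differs from the reduced form by the pullback of a form
on that curve. We can choose it to be symplectic near these curves. The
two forms then have the same cut $(Y,D)$, and for a thin cut the new
class lies in $\cP(Y,D)$. By Lemma~\ref{regular}, we may assume that the
two forms on $Y$ tame the same $J$. The segment between them gives a
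deformation on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Choose an increasing diffeomorphism $h$ of $\R$ that is a translation
near each critical value and has $h(H(p))=\alpha(p)$ for every fixed
point $p$. Represent $\alpha$ by a closed invariant form $\omega'$ with
moment map $h\circ H$ that equals $\omega$ near the fixed points. Let
$w'_t$ be the class that it induces on $X_t$, and let
$\lambda_0<\dots<\lambda_m$ be the critical values of $H$.

\emph{Positivity.} For $0<k<m$, take the resolution $(Y_k,D_k)$ that
Lemma~\ref{cut} gives at $\lambda_k$. At the points of type I, choose
truncations that contain an edge parallel to the face $z_0=0$. Then
$Y_k$ is also a resolution of the reduced spaces just above $\lambda_k$,
along the vanishing set of the reversed action. Let $\pr$ be the
orthogonal projection of $H^2(Y_k;\R)$ onto the complement of the curves
that are collapsed at level $\lambda_k$. Inside the image of $\pr$, the
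positive classes form an open convex cone $\cK_k$, and this cone is the
same from both sides. By Lemma~\ref{cut}, $\pr\rho^*w'_t$ is an affine
function of $h(t)$ on the whole interval
$(\lambda_{k-1},\lambda_{k+1})$. Let $u_k$ be its value at $\lambda_k$.

For $t\ne\lambda_k$ in this interval, $w'_t$ is positive on the spheres
that shrink at $\lambda_k$, because $\omega'=\omega$ near the fixed
points. With Lemma~\ref{K}, this has two consequences.
\begin{enumerate}
\item[(i)] If $u_k\in\cK_k$, then $w'_t\in\cK(X_t)$ for all regular $t$
near $\lambda_k$. This follows from (F3).
\item[(ii)] If $w'_t\in\cK(X_t)$, then $\pr\rho^*w'_t\in\cK_k$. Indeed,
the projection adds a non-negative combination of collapsed curves. This
does not decrease the square, or the value on $\cE_D$, or the value on
any component of $D_k$ that is not collapsed.
\end{enumerate}
Near $\lambda_0$ and $\lambda_m$ we have $w'_t=[\omega_t]$. So, if
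$u_k\in\cK_k$ for all $k$, then (i) and convexity give
$w'_t\in\cK(X_t)$ for all regular $t$.

Consider the segment from the class of $(\omega,H)$ to $\alpha$. All its
classes satisfy the hypothesis of the theorem. Those with $u_k\in\cK_k$
for all $k$ form a nonempty open subset. We claim that this subset is
closed. For a class in its closure, every $w'_t$ lies in the closure of
$\cK(X_t)$. Suppose inductively that $w'_{t_-}\in\cK(X_{t_-})$ for some
$t_-$ just above $\lambda_{k-1}$; this holds for $k=1$. Choose any
$t_+\in(\lambda_k,\lambda_{k+1})$. By (ii), $u_k$ lies strictly between
a point of $\cK_k$ and a point of its closure. So $u_k\in\cK_k$, and (i)
continues the induction. This proves the claim, and so $u_k\in\cK_k$ for
$\alpha$ itself.

\emph{Construction.} As in Lemma~\ref{along S}, modify $\omega'$ so that
its reduced forms agree with those of $\omega$ near the special points,
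and are positive on the tangent and normal planes of the branch curves.
Then all the forms $\omega^s=(1-s)\omega+s\omega'$ are nondegenerate
near the points with nontrivial stabilizer.

First consider a short interval about $\lambda_k$, over which the cores
lie in the region where $\omega'=\omega$. Apply Lemma~\ref{cut} to the
path $\omega^s$. For a thin cut, the resulting classes lie in
$\cP(Y_k,D_k)$. By Lemma~\ref{regular}, with one fixed regular $J$, we
can add differentials of basic forms so that all the $\omega^s$ become
symplectic over this interval, while $\omega^0$ is unchanged. Cut off
these corrections just outside the interval.

Now consider one of the remaining intervals of regular values, and again
apply Lemma~\ref{cut} to the path $\omega^s$. We get closed forms
$\homega^s_t$ on a manifold $Y$, with classes in $\cP(Y,D)$. They are
symplectic when $s=0$, and when $t$ is near either end of the interval.
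Going around three sides of the square of parameters, we obtain a
regular path $J_t$ that is tamed by $\homega^1_t$ for $t$ near the two
ends, and along $D$ for all $t$. By Lemma~\ref{regular}, we can make all
the $\homega^1_t$ symplectic without changing them near $D$ or near the
ends. Doing this for each interval turns $\omega^1$ into an invariant
symplectic form in the class $\alpha$.
\end{proof}

\end{document}
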